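\documentclass{amsart}
\usepackage{amssymb,amsthm}

\def\co{\colon\thinspace}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\mc}[1]{\mathcal{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}[theorem]
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[Profinite closures of quasi-convex subgroups]{Profinite closures of quasi-convex subgroups of linear hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
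We prove that the profinite closure of any finitely generated subgroup of any finitely presented group is encoded in the closure of a quasi-convex subgroup of a linear hyperbolic group. Such closures can therefore have unsolvable membership problem. The main tool is the Galois action on polygons of algebraic curves, which yields non-separable quasi-convex subgroups in all cocompact Deligne--Mostow lattices in $\PU(2,1)$, including the non-arithmetic ones.
\end{abstract}

\maketitle

\tableofcontents

The \emph{closure} $\overline H$ of a subgroup $H<G$ is the set of $g\in G$ such that $\rho(g)\in\rho(H)$ for every homomorphism $\rho$ from $G$ to a finite group. It is a subgroup, and it records what finite quotients can see of $H$. We call $H$ \emph{separable} if $\overline H=H$, and \emph{dense} if $\overline H=G$. A hyperbolic group is \emph{QCERF} if all its quasi-convex subgroups are separable. By \emph{linear} we mean linear over $\C$.

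Agol, Groves and Manning \cite{agm} showed that residual finiteness of all hyperbolic groups would force $\overline H=H$ for every quasi-convex $H$. That hypothesis is now known to be false \cite{openai}. One might still hope that in a hyperbolic group which \emph{is} residually finite, or even linear, the closure of a quasi-convex subgroup retains some geometry. We show that it can be as complicated as the closure of any finitely generated subgroup of any finitely presented group.

\begin{theorem}\label{t:main}
Let $Q$ be a finitely presented group. There are a torsion-free linear hyperbolic group $G$, a subgroup $R<G$, and a homomorphism $\eta\co G\to Q$ with $\eta(R)=Q$, with the following property. For every finitely generated $S<Q$ there is a quasi-convex subgroup $H<G$ of infinite index so that:
\begin{enumerate}
\item $\eta(\overline H)=\overline S$;
\item an element $g\in R$ lies in $\overline H$ if and only if $\eta(g)\in\overline S$; and
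\item $H$ is dense in $G$ if and only if $S$ is dense in $Q$.
\end{enumerate}
A presentation of $G$ and generators of $H$ can be computed from a presentation of $Q$ and generators of $S$.
\end{theorem}

Membership in a quasi-convex subgroup is always decidable. The next statement shows how different its closure can be.

\begin{corollary}\label{c:undecidable}
\leavevmode
\begin{enumerate}
\item Some torsion-free linear hyperbolic group has a quasi-convex subgroup whose closure has unsolvable membership problem. This closure is not finitely generated.
\item No algorithm decides whether a quasi-convex subgroup of a torsion-free linear hyperbolic group is dense, given a presentation of the group and generators of the subgroup.
\end{enumerate}
\end{corollary}

\begin{remark}
Cubulated hyperbolic groups are QCERF by the work of Agol \cite{agol} and Haglund--Wise \cite{hw}, so the groups in Corollary \ref{c:undecidable}(1) cannot be cubulated. The non-residually finite group of \cite{openai} and the non-sofic group of Sandhu and Thom \cite{st} come from a rank inequality which forces an element to die in finite quotients. Those groups are not linear, and we do not use them.

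Without the word ``quasi-convex'', Corollary \ref{c:undecidable} follows from the Rips construction \cite{rips} and the theorems of Slobodskoi \cite{slob} and Bridson--Wilton \cite{bw}. Without the word ``linear'', one can combine those theorems with \cite{openai} and take $H$ trivial. The content here is that both conditions can be imposed together.
\end{remark}

The Rips construction turns $S$ into a finitely generated subgroup of a linear hyperbolic group, but this subgroup is usually distorted. We would like to make it quasi-convex by multiplying its generators by long elements, without changing its closure. The long elements must be visible in the closure of the new subgroup, although they do not belong to that subgroup. A single non-separable quasi-convex subgroup of a linear hyperbolic group supplies enough of them. We find one in complex hyperbolic geometry. Write $\B$ for the unit ball in $\C^2$ with its complex hyperbolic metric.

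\begin{theorem}\label{t:ball}
Let $\Lambda<\PU(2,1)$ be a torsion-free cocompact lattice. Suppose that $\Lambda\backslash\B$ has an effective ample divisor whose components are all (immersed) totally geodesic curves. Then $\Lambda$ is not QCERF.

In particular, no cocompact Deligne--Mostow lattice in $\PU(2,1)$ is QCERF, whether or not it is arithmetic.
\end{theorem}

The multiplication of generators is carried out by the next theorem. The device of absorbing elements of a closure in this way goes back to the work on engulfing by Long \cite{long}, Niblo--Williams \cite{nw} and Minasyan \cite{min}.

\begin{theorem}\label{t:technical}
Let $\Lambda$ and $R$ be hyperbolic groups. Suppose that $E<\Lambda$ is quasi-convex and that $d\in\overline E\smallsetminus E$ has infinite order. Let $G=\Lambda*\langle z\rangle*R$, where $z$ has infinite order. For every finitely generated $K<R$, there is a quasi-convex subgroup $H<G$ of infinite index which has the same closure as $\Lambda*\langle z\rangle*K$. Generators of $H$ are explicit words in $d$, $z$, and non-trivial generators of $E$, $\Lambda$ and $K$.
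\end{theorem}

\begin{proof}[Proof of Theorem \ref{t:main} from Theorems \ref{t:ball} and \ref{t:technical}]
Fix a torsion-free subgroup $\Lambda$ of finite index in a cocompact Deligne--Mostow lattice in $\PU(2,1)$. It is not QCERF, so we may also fix a quasi-convex $E<\Lambda$ and some $d\in\overline E\smallsetminus E$. These data do not depend on $Q$.

The construction of Rips \cite{rips} computes a $C'(1/6)$ presentation, without proper powers, of a group $R$ and an epimorphism $\eta\co R\to Q$ whose kernel has two explicit generators. The group $R$ is torsion-free and hyperbolic. It is cubulated \cite{wise}, and hence linear \cite{agol,hw}. Let $G=\Lambda*\langle z\rangle*R$. This group is torsion-free and hyperbolic, and it is linear because free products of finitely generated linear groups are linear \cite{shalen}. Let $r\co G\to R$ be the retraction killing $\Lambda$ and $z$, and extend $\eta$ to $G$ as $\eta\circ r$.

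Let $K=R\cap\eta^{-1}(S)$. It is finitely generated, and Dehn's algorithm lets us discard any trivial generators. Since $K$ contains the kernel of $R\to Q$, its closure in $R$ is $K'=R\cap\eta^{-1}(\overline S)$. Let $H$ be given by Theorem \ref{t:technical}. Homomorphisms are continuous in the profinite topology, so
\[ K'\subseteq\overline H \quad\text{and}\quad r(\overline H)\subseteq K'. \]
This gives (1) and (2). If $\overline S=Q$, then $\overline H$ contains $\Lambda$, $z$ and $K'=R$, so $H$ is dense. The converse follows from (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:undecidable}]
By Slobodskoi's theorem \cite{slob}, in the form given in \cite[Section 2]{bw}, there is a finitely presented group $Q$ for which no algorithm decides whether a word dies in every finite quotient. Apply Theorem \ref{t:main} with $S=\{1\}$. By conclusion (2), membership in $\overline H$ is undecidable. The words representing elements outside $\overline H$ can be enumerated by listing finite quotients of $G$. If $\overline H$ were finitely generated, the words representing its elements could be enumerated as well, and membership would be decidable.

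For the second assertion, no algorithm decides whether a finitely presented group has a non-trivial finite quotient \cite[Theorem A]{bw}. Apply conclusion (3) with $S=\{1\}$.
\end{proof}

Sections \ref{s:galois}--\ref{s:ball} contain the proof of Theorem \ref{t:ball}, and Section \ref{s:technical} that of Theorem \ref{t:technical}.

\section{The Galois action on paths}\label{s:galois}

We recall what we need from \cite{sga1}. Paths are composed from left to right.

Let $V$ be a connected complex projective variety, and let $a,b\in V$. A \emph{profinite path} from $a$ to $b$ is a family of bijections $Y_a\to Y_b$ between the fibers of the finite \'etale covers $Y\to V$, natural in $Y$. Profinite paths form a groupoid. An ordinary path determines a profinite path by lifting. By the Riemann existence theorem, the group of profinite loops at $a$ is the profinite completion $\hat\pi_1(V,a)$ of the topological fundamental group.

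Suppose that $V$, $a$ and $b$ are defined over a subfield $k\subset\C$, with algebraic closure $\bar k\subset\C$. Base change from $\bar k$ to $\C$ does not change the category of finite \'etale covers. Hence $\Gal(\bar k/k)$ acts on the profinite paths from $a$ to $b$. We use two properties of this action.
\begin{enumerate}
\item It fixes constant paths, and it commutes with composition and with morphisms defined over $k$.
\item If the cover $Y$ is defined over $k$, then $\sigma(p)$ acts on $Y_a$ as $\sigma\circ p\circ\sigma^{-1}$.
\end{enumerate}

The following lemma is Grothendieck's argument for the injectivity half of the section conjecture \cite{groth}.

\begin{lemma}\label{l:moves}
Let $k\subset\C$ be a finitely generated field. Let $C$ be a smooth projective curve of positive genus over $k$, and let $x\neq y$ be $k$-rational points. No profinite path from $x$ to $y$ is fixed by all of $\Gal(\bar k/k)$.
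\end{lemma}
\begin{proof}
Embed $C$ in its Jacobian $J$ so that $x$ goes to $0$. Then $y$ goes to a non-zero point $P\in J(k)$. Multiplication by $n$ on $J$ pulls back to a finite \'etale cover of $C$ defined over $k$. The fiber over $x$ is the $n$-torsion subgroup of $J(\bar k)$, and the fiber over $y$ is $\{P'\in J(\bar k)\mid nP'=P\}$.

A fixed path gives a Galois equivariant bijection between these fibers. It sends $0$ to a $k$-rational point, so $P\in nJ(k)$ for every $n\geq1$. But $J(k)$ is finitely generated by the Mordell--Weil--N\'eron theorem \cite{ln}. Hence $P=0$, a contradiction.
\end{proof}

\begin{definition}\label{d:polygon}
Let $X$ be a connected complex projective variety. A \emph{polygon} in $X$ consists of smooth connected projective curves $C_1,\ldots,C_m$, morphisms $f_i\co C_i\to X$, and paths $p_i$ in $C_i$ from $x_i$ to $y_i$, so that:
\begin{enumerate}
\item $f_i(y_i)=f_{i+1}(x_{i+1})$, with indices taken modulo $m$; and
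\item the loop $f_1(p_1)\cdots f_m(p_m)$ is null-homotopic in $X$.
\end{enumerate}
Base $X$ at $f_1(x_1)$, and let $q_i=f_1(p_1)\cdots f_{i-1}(p_{i-1})$. The \emph{side homomorphisms} are
\[ \phi_i\co\pi_1(C_i,x_i)\to\pi_1(X),\qquad \phi_i(h)=q_i\,f_i(h)\,q_i^{-1}. \]
We write $\hat\phi_i$ for their extensions to profinite completions.
\end{definition}

A polygon produces a relation in $\hat\pi_1(X)$ which need have no counterpart in $\pi_1(X)$. The model is the pentagon relation of Drinfeld \cite{drinfeld} and Ihara \cite{ihara}, which arises in the same way from the moduli space of five points on the line.

\begin{proposition}\label{p:relation}
Suppose given a polygon in which $C_1$ has positive genus and $x_1\neq y_1$. There are $h_i\in\hat\pi_1(C_i,x_i)$, with $h_1\neq1$, so that
\[ \hat\phi_1(h_1)\cdots\hat\phi_m(h_m)=1. \]
\end{proposition}
\begin{proof}
The varieties $X$ and $C_i$, the maps $f_i$, and the points $x_i,y_i$ are all defined over some finitely generated $k\subset\C$. By Lemma \ref{l:moves}, some $\sigma\in\Gal(\bar k/k)$ moves $p_1$. Write $\sigma(p_i)=h_ip_i$, where $h_i$ is a profinite loop at $x_i$. Then $h_1\neq1$.

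Apply $\sigma$ to the equation $q_{m+1}=f_1(p_1)\cdots f_m(p_m)=1$. Since $f_i(p_i)=q_i^{-1}q_{i+1}$ and $q_1=1$, we obtain
\[ 1=\prod_{i=1}^m f_i(h_i)f_i(p_i)=\Big(\prod_{i=1}^m q_if_i(h_i)q_i^{-1}\Big)q_{m+1}=\prod_{i=1}^m\hat\phi_i(h_i).\qedhere \]
\end{proof}

\section{Polygons and separability}

The relation in Proposition \ref{p:relation} survives when the curves are replaced by finite covers. In a hyperbolic group, deep covers generate a free product. This standard ping-pong fact is due to Gitik \cite{gitik} in the case of two subgroups.

\begin{lemma}\label{l:pingpong}
Let $P_1,\ldots,P_m$ be quasi-convex subgroups of a hyperbolic group $\Lambda$, with $P_i\cap P_j=\{1\}$ for $i\neq j$. There is an $\ell$ with the following property. If each $D_i<P_i$ has finite index and contains no non-trivial element of length less than $\ell$, then $D_1*\cdots*D_m\to\Lambda$ is injective and has quasi-convex image.
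\end{lemma}
\begin{proof}
We first bound the Gromov product $(a\cdot b)_1$ for $a\in P_i$, $b\in P_j$ and $i\neq j$. For each integer $0\le s\leq(a\cdot b)_1$, there are $a_s\in P_i$ and $b_s\in P_j$ uniformly close to the point at distance $s$ along $[1,a]$. The elements $a_s^{-1}b_s$ lie in a fixed finite set. If $(a\cdot b)_1$ were large, we would have $a_s^{-1}b_s=a_t^{-1}b_t$ for some $s,t$ far apart. Then $a_ta_s^{-1}=b_tb_s^{-1}$ would be a non-trivial element of $P_i\cap P_j$. So these Gromov products are bounded by a constant $A$.

A reduced word in $D_1*\cdots*D_m$ therefore traces a broken geodesic whose segments have length at least $\ell$, and whose corners have Gromov product at most $A$. On scales less than $\ell$, this is a quasi-geodesic with constants independent of $\ell$. For large $\ell$, the local-to-global principle \cite[Chapter 3]{cdp} makes it a uniform quasi-geodesic with distinct endpoints. This proves injectivity.

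Each $D_i$ is quasi-convex, so the broken geodesic stays a bounded distance from the image of the free product. By stability of quasi-geodesics, so does any geodesic with the same endpoints.
\end{proof}

The next theorem applies to any projective variety and involves no arithmeticity assumption.

\begin{theorem}\label{t:polygon}
Suppose given a polygon in $X$ in which $C_1$ has positive genus, and in which $p_1$ lifts to a path with distinct endpoints in the universal cover of $C_1$. Let $\psi\co\pi_1(X)\to\Lambda$ be a homomorphism to a hyperbolic group. Suppose that the maps $\psi\circ\phi_i$ are injective, and that their images $P_i$ are quasi-convex and intersect trivially in pairs. Then $\Lambda$ is not QCERF.
\end{theorem}
\begin{proof}
Identify $\pi_1(C_i,x_i)$ with $P_i$. Surface groups are residually finite, so we may choose finite index subgroups $D_i<P_i$ as in Lemma \ref{l:pingpong}. If $p_1$ is a loop, then it is a non-trivial element of $P_1$, and we also require $p_1\notin D_1$.

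Replace each $C_i$ by the based cover corresponding to $D_i$, and each $p_i$ by its lift starting at the basepoint. The result is again a polygon, and now $x_1\neq y_1$. Proposition \ref{p:relation} gives elements $h_i$ of the profinite completions $\hat D_i$, with $h_1\neq1$, whose images satisfy
\begin{equation}\label{e:relation}
h_1\cdots h_m=1\quad\text{in }\hat\Lambda.
\end{equation}

Choose an epimorphism $\theta\co D_1\to F$ onto a finite group with $\theta(h_1)\neq1$, and choose $d\in D_1$ with $\theta(d)=\theta(h_1)$. The subgroup $D=\langle D_1,\ldots,D_m\rangle$ of $\Lambda$ is the free product of the $D_i$. So $\theta$ extends to $D$, killing $D_2,\ldots,D_m$. Let $E$ be the kernel of this extension. It has finite index in $D$, so it is quasi-convex, and $d\notin E$.

We show that $d\in\overline E$. Let $\rho$ be a homomorphism from $\Lambda$ to a finite group. Since $D_i$ is dense in $\hat D_i$, there are $d_i\in D_i$ with $\rho(d_i)=\rho(h_i)$ for each $i$, and also $\theta(d_1)=\theta(h_1)$. Let $w=d_1\cdots d_m$. Then $\theta(w)=\theta(d)$, while $\rho(w)=1$ by \eqref{e:relation}. Thus $dw^{-1}\in E$ and $\rho(dw^{-1})=\rho(d)$.
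\end{proof}

\section{Ball quotients}\label{s:ball}

Let $\Lambda<\PU(2,1)$ be a torsion-free cocompact lattice. Then $\Lambda$ is hyperbolic, and $X=\Lambda\backslash\B$ is a smooth projective surface. A \emph{complex geodesic} is a non-empty intersection of $\B$ with a complex affine line. Complex geodesics are convex, and two distinct ones meet in at most one point. The preimage in $\B$ of a totally geodesic curve in $X$ is a locally finite union of complex geodesics, each of which has cocompact stabilizer in $\Lambda$.

\subsection{Ample divisors contain polygons}

\begin{lemma}\label{l:cycle}
Suppose that $Z\subset X$ is the support of an effective ample divisor with totally geodesic components. The preimage of $Z$ in $\B$ contains distinct complex geodesics $L_1,\ldots,L_m$ and distinct points $v_1,\ldots,v_m$, with $m\geq 3$, so that $v_i,v_{i+1}\in L_i$ for all $i$ modulo $m$.
\end{lemma}
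\begin{proof}
By the Lefschetz theorem for ample divisors \cite[Section 3.1]{laz}, $Z$ is connected and $\pi_1(Z)\to\pi_1(X)$ is surjective. Hence the preimage $\tilde Z\subset\B$ is connected.

Form a bipartite graph $T$. It has a vertex for each complex geodesic in $\tilde Z$ and a vertex for each point lying on two or more of them, and its edges record incidence. This graph is connected. The group $\Lambda$ acts freely on $\B$, so it acts on $T$ with trivial edge stabilizers. It fixes no vertex, since it is cocompact on $\B$.

If $T$ were a tree, then $\Lambda$ would split over the trivial group. This is impossible, because $\Lambda$ is one-ended. An embedded cycle in $T$ gives the required configuration.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem \ref{t:ball}]
Take $L_i$ and $v_i$ from Lemma \ref{l:cycle}, and let $P_i$ be the stabilizer of $L_i$ in $\Lambda$. The quotient $C_i=P_i\backslash L_i$ is a compact Riemann surface of genus at least two. The natural map $f_i\co C_i\to X$ is holomorphic, and hence algebraic. Let $p_i$ be the image in $C_i$ of the segment $[v_i,v_{i+1}]$. These segments form a loop in $\B$, so we have a polygon in $X$.

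Use $v_1$ to identify $\pi_1(X)$ with $\Lambda$. The side homomorphisms are then the inclusions $P_i<\Lambda$. Each $P_i$ is quasi-convex, since it acts cocompactly on a convex set. A non-trivial element of $P_i\cap P_j$ would be loxodromic with axis in $L_i\cap L_j$, which is impossible for $i\neq j$. Finally $v_1\neq v_2$. Theorem \ref{t:polygon} applies, with $\psi$ the identity.
\end{proof}

\subsection{Deligne--Mostow lattices}

Let $\mu_1,\ldots,\mu_5\in(0,1)$ be rational weights with sum $2$, no two of which sum to $1$. Consider the $5$-tuples of points of $\PP^1$ in which each set of coinciding points has total weight less than $1$. Their quotient by $\mathrm{PGL}_2(\C)$ is a normal projective surface $Y$. Let $\Delta\subset Y$ be the locus where some two of the points coincide.

Suppose that $(1-\mu_i-\mu_j)^{-1}$ is an integer whenever $i\neq j$ and $\mu_i+\mu_j<1$. Deligne and Mostow \cite{dm} construct a cocompact lattice $\Gamma<\PU(2,1)$ and an isomorphism $\Gamma\backslash\B\cong Y$ under which the preimage of $\Delta$ in $\B$ is a locally finite union of complex geodesics. Mostow \cite{mostow} proves the same under a weaker half-integrality condition, with $Y$ and $\Delta$ replaced by their quotients by a finite group permuting points of equal weight. These groups $\Gamma$ are the cocompact Deligne--Mostow lattices referred to in Theorem \ref{t:ball}.

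\begin{example}
The weights $\frac1{15}(4,6,6,6,8)$ satisfy the integrality condition. The resulting cocompact lattice is not arithmetic \cite{dm}.
\end{example}

\begin{proof}[Proof of the second assertion of Theorem \ref{t:ball}]
Let $\Lambda<\Gamma$ be torsion-free of finite index, and let $X=\Lambda\backslash\B$. The map $X\to Y$ is a finite morphism. The preimage $Z$ of $\Delta$ is a union of totally geodesic curves.

The surface $Y\smallsetminus\Delta$ is the complement of finitely many lines in $\C^2$, or a quotient of such a complement by a finite group. It is affine, and therefore so is $X\smallsetminus Z$. By Goodman's theorem \cite{goodman}, the complement of an affine open subset of a smooth projective surface is the support of an effective ample divisor. The first assertion now shows that $\Lambda$ is not QCERF.

A non-separable quasi-convex subgroup of $\Lambda$ is also quasi-convex and non-separable in $\Gamma$, so $\Gamma$ is not QCERF either.
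\end{proof}

\section{Proof of Theorem \ref{t:technical}}\label{s:technical}

Let $G_K=\Lambda*\langle z\rangle*K$. Choose generators $a_1,\ldots,a_n$ of $G_K$ so that $a_1=z$ and each other $a_i$ is a non-trivial element of $\Lambda$ or of $K$. Set
\[ e=zdz^{-1},\qquad w_i=d\,e^{i}a_i\,e^{i}d^{-1},\qquad H=\langle E,\ zEz^{-1},\ w_1,\ldots,w_n\rangle. \]

\subsection{The closure of $H$}

Since $d\in\overline E$, both $d$ and $e$ lie in $\overline H$. So does each $w_i$, and therefore so does each $a_i$. Thus $H\subseteq G_K\subseteq\overline H$, and the two subgroups have the same closure.

\subsection{The coset space of $H$}

We construct a right $G$-set $\Omega$ by specifying orbits of the three free factors. Start with the following disjoint sets.
\begin{enumerate}
\item Two copies $A$ and $A'$ of the $\Lambda$-set $E\backslash\Lambda$, with basepoints $o$ and $o'$. Note that $od\neq o$, because $d\notin E$.
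\item A free $\Lambda$-orbit $B$, with basepoint $b$. The points $bd^j$ are distinct, because $d$ has infinite order.
\item For $2\leq i\leq n$, a free orbit $O_i$ of the factor containing $a_i$, with two chosen points $s_i$ and $t_i=s_ia_i$. These points are distinct, because $a_i\neq1$.
\end{enumerate}
Declare that $z$ sends
\[ o\mapsto o',\qquad od\mapsto b,\qquad bd\mapsto bd^{-1},\qquad s_i\mapsto bd^{i},\qquad t_i\mapsto bd^{-i}\qquad(2\leq i\leq n). \]
The points in this list are all distinct. Call them the \emph{marked} points. Extend each of the listed pairs to its own free $\langle z\rangle$-orbit by adding new points.

Whenever a point does not yet lie in an orbit of one of the three factors, attach at that point a free orbit of that factor, all of whose other points are new. Repeating this indefinitely produces a set $\Omega$ with an action of each factor, and hence an action of $G$.

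Let $\mc{G}$ be the incidence graph between the points of $\Omega$ and the orbits of the three factors. Let $\mc{G}_0$ be the finite subgraph spanned by the marked points, the orbits $A$, $A'$, $B$, $O_i$, and the $\langle z\rangle$-orbits of the listed pairs. Then $\mc{G}_0$ is connected, and $\mc{G}$ is obtained from it by attaching trees. In particular $\Omega$ is an infinite transitive $G$-set. The only orbits which can fail to be free are $A$ and $A'$.

\begin{lemma}\label{l:stabilizer}
The stabilizer of $o$ is $H$. In particular, $H$ has infinite index.
\end{lemma}
\begin{proof}
Write $H_o$ for the stabilizer. Consider the Bass--Serre tree with vertex set
\[ G\ \sqcup\ G/\Lambda\ \sqcup\ G/\langle z\rangle\ \sqcup\ G/R. \]
Its quotient by $H_o$ is $\mc{G}$. By \cite{serre}, $H_o$ is generated by the vertex groups together with elements representing a basis of $\pi_1(\mc{G}_0,o)$. The vertex groups at $A$ and $A'$ are $E$ and $zEz^{-1}$, and all others are trivial.

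The graph $\mc{G}_0$ is a tree with $n$ circles attached at the vertex $B$, and the element $dz$ carries $o$ to $b$. The first circle passes through $bd$ and $bd^{-1}$. It is represented by
\[ (dz)\,dzd\,(dz)^{-1}=w_1. \]
For $i\geq2$, the $i$th circle passes through $bd^i$, $s_i$, $t_i$ and $bd^{-i}$. It is represented by
\[ (dz)\,d^iz^{-1}a_izd^i\,(dz)^{-1}=w_i.\qedhere \]
\end{proof}

\subsection{The subgroup $H$ is quasi-convex}

Generate $G$ by a union of finite generating sets of the three factors. By Lemma \ref{l:stabilizer}, $\Omega$ is the vertex set of the Schreier graph of $H$. We must show that a geodesic word representing some $h\in H$ traces a loop at $o$ which stays in a bounded neighborhood of $o$, independent of $h$.

Let $h=g_1\cdots g_l$ be the free product normal form. A geodesic word for $h$ is a concatenation of geodesic words for the syllables $g_j$ in their respective factors. Let $u_j=og_1\cdots g_j$, so that $u_0=u_l=o$.

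Every $u_j$ is marked. Indeed, the normal form defines a closed walk in $\mc{G}$ which alternates between the points $u_j$ and the orbits joining them. If this walk entered an attached tree, it would have to turn back at some vertex outside $\mc{G}_0$. Turning back at a point would mean that two consecutive syllables lie in the same factor. Turning back at an orbit would mean that a syllable fixes a point of a free orbit, and so is trivial. Neither can happen in a normal form.

It remains to control the path between two consecutive marked points. If $g_j$ is read in a free orbit, then it is determined by that orbit and by $u_{j-1}$ and $u_j$. There are only finitely many such syllables.

If $g_j$ is read in $A$, then $u_{j-1}=E\gamma$ and $u_j=E\gamma'$ for some $\gamma,\gamma'\in\{1,d\}$. The geodesic in $\Lambda$ from $\gamma$ to $\gamma g_j$ has both endpoints within $|d|$ of $E$. Since $E$ is quasi-convex, this geodesic stays a bounded distance from $E$. Its image in $A$ therefore stays a bounded distance from $o$. The same argument applies in $A'$, whose only marked point is $o'$.

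Thus $H$ is quasi-convex, and Theorem \ref{t:technical} is proved. \qed

\section{Conclusion}

Linearity does not rescue the conclusion of \cite{agm}, nor even the weaker hope that closures of quasi-convex subgroups are finitely generated or computable. Two natural questions are not settled by our arguments.

First, the subgroups in Corollary \ref{c:undecidable} are never separable. We do not show that separability of a quasi-convex subgroup, or residual finiteness of a hyperbolic group, is undecidable.

Second, Theorem \ref{t:polygon} needs algebraic curves whose fundamental groups are quasi-convex and independent. It says nothing about ball quotients without such curves, and nothing about real hyperbolic lattices. Complex hyperbolic lattices in dimension at least two are not cubulated \cite{dg}, so the usual source of separability is unavailable for all of them. This suggests that the hypothesis on divisors in Theorem \ref{t:ball} is unnecessary.

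\begin{conjecture}
No cocompact lattice in $\PU(n,1)$ with $n\geq2$ is QCERF.
\end{conjecture}

\end{document}
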